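\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conditions}[theorem]{Conditions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\La}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
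\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\title{An Arakelov inequality for Shimura varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cS$ be the reduction of an arbitrary Shimura variety at a large prime $p$. We show that every morphism to $\cS$ from a curve of genus $g$ with $s$ punctures has a $p$-Hecke translate of height at most $p^e\max(0,2g-2+s)$, with $e$ independent of $p$ and of the curve. The translate is defined on a separable cover of bounded degree, and on the curve itself in the generically $\mu$-ordinary case. Examples show that neither the cover nor the power of $p$ can be removed in general.

We deduce that morphisms to $\cS$ from a variety of any dimension over a finite field form finitely many $p$-Hecke orbits. We also bound the number of orbits with maximal monodromy uniformly over all curves of given type.
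\end{abstract}

\section{Introduction}

\subsection{Curves}

For a smooth curve $C$ of genus $g$ with $s$ geometric punctures, put $\chi(C)=\max(0,2g-2+s)$. The Arakelov inequality \cite{Fal,Del} says that the Hodge bundle of a complex abelian scheme over $C$ has degree at most $\chi(C)$ times half the relative dimension. It is the source of the boundedness in the Shafarevich problem over function fields.

In characteristic $p$ no such inequality holds, since Frobenius multiplies degrees by $p$. For families of curves it is enough to assume that the Kodaira--Spencer map is nonzero \cite{LSZ}. For abelian varieties this is not enough, even with full monodromy \cite{Che}.

Bakker, Shankar and Tsimerman \cite{BST25} showed that boundedness returns if one works up to $p$-Hecke correspondences. Let $S$ be a Shimura variety with datum $(G,X)$, and let $\cS$ be its integral canonical model at a place $v$ of large residue characteristic $p$. Measure degrees by the Griffiths bundle of a faithful representation $V$ of $G$. Their Theorem 1.5 gives, for each curve $C$ over a finite field or over $\ol\F_p$, an integer $M(C,S)$ such that every generically ordinary map $C\to\cS$ has a $p$-Hecke translate of degree at most $M(C,S)$. For the Siegel moduli space they do not need ordinarity. The integer comes from finiteness theorems for local systems, and the proof does not control its dependence on $C$.

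We prove a bound of the classical shape, on every Newton stratum and over every perfect field. Write $k_v$ for the residue field of $v$. If $C'\to C$ is finite, the \emph{height} $h(f')$ of $f':C'\to\cS$ is its Griffiths degree divided by $\deg(C'/C)$.

\begin{theorem}\label{thm:main}
There is an integer $e=e(G,X,V)$ such that, for all but finitely many places $v$, the following holds with some $d=d(S,v)$. Let $k\supset k_v$ be a perfect field, $C/k$ a smooth geometrically connected curve, and $f:C\to\cS$ any morphism. Then there are a finite separable cover $C'\to C$ of degree at most $d$, and a morphism $f':C'\to\cS$ in the $p$-Hecke orbit of $f|_{C'}$, such that
\[ h(f')\le p^e\,\chi(C). \]
If $f$ is generically $\mu$-ordinary, in particular if it is generically ordinary, one can take $C'=C$.
\end{theorem}

Thus $M(C,S)=p^e\chi(C)$ works in \cite{BST25}. Also, every map from a curve with $\chi(C)=0$ is in the orbit of a constant map.

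\subsection{Finiteness}

Because Theorem \ref{thm:main} is uniform in $C$ and $k$, it strengthens both finiteness statements of \cite[Thm 1.5]{BST25}. We continue to exclude finitely many places.

\begin{theorem}\label{thm:higher}
Let $B$ be an integral scheme of finite type over $k_v$, of any dimension. The morphisms $B\to\cS$ form finitely many $p$-Hecke orbits.
\end{theorem}

Fix a prime $\ell\ne p$. A map has \emph{maximal monodromy} if its geometric $\ell$-adic monodromy is Zariski dense in $G^{\ad}$.

\begin{theorem}\label{thm:uniform}
Let $C$ be a smooth connected curve over an algebraically closed field containing $k_v$. The number of $p$-Hecke orbits of morphisms $C\to\cS$ with maximal monodromy is finite, and bounded in terms of $S$, $v$, $\ell$ and $\chi(C)$.
\end{theorem}

\subsection{Optimality}

The bound $p^e\chi(C)$ is sharp up to the value of $e$: for certain Shimura curves over totally real fields of degree $m$, one cannot do better than $2p^{m-1}\chi(C)$ (\S\ref{ss:curves}). One would also like to have $C'=C$ in all cases. This is false, even if $p^e\chi(C)$ is replaced by an arbitrary function of $p$ and $\chi(C)$.

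\begin{theorem}\label{thm:counter}
Let $\cS$ be the moduli space of principally polarized abelian varieties with a $\Z[i]$-action of signature $(8,7)$ and full level $3$ structure. Let $p\equiv-1\pmod{20}$ be large. There are curves $C_t/\ol\F_p$ with $\chi(C_t)$ bounded, and maps $f_t:C_t\to\cS$, such that the least degree of a map $C_t\to\cS$ in the $p$-Hecke orbit of $f_t$ is unbounded as $t$ varies.
\end{theorem}

\begin{remark}
We do not determine the best $e$, and neither $d$ nor the set of excluded places is explicit. Outside the $\mu$-ordinary locus, for one fixed curve over an infinite field, we do not decide whether some bound depending on that curve holds with $C'=C$.
\end{remark}

\subsection{Proof outline}

We extend the height to a function $\Phi$ on all lattices in the generic fiber of the $F$-isocrystal of $f$, and then to the Bruhat--Tits building. This function is convex, nonnegative, and multiplied by $p$ under Frobenius. The proof has two parts.
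\begin{enumerate}
\item We find a point of the building of $G$ near which $\Phi\le p^{O(1)}\chi(C)$. Langton's algorithm \cite{Lgt} gives a lattice of small height, which need not respect Frobenius or the $G$-structure. Boundedly many sums and intersections repair the first defect. Projection to the building of $G$ repairs the second, and does not increase $\Phi$.
\item We realize a nearby lattice by three Hecke correspondences, controlling the field of definition of each.
\end{enumerate}
For abelian varieties, changing the Hodge bundle by isogenies is a theme of \cite{Yua}. The lattices we aim for are Zink's completely slope divisible ones \cite{Zin}, which Oort \cite{Oor} used as a transversal to isogeny classes. Part (2) uses the Serre--Tate theorem of Madapusi--Youcis \cite{MY} and a reduction to the superbasic case as in \cite{CKV}. We do not use Rapoport--Zink uniformization for exceptional types, which is announced in \cite{MY} as work of Lee--Madapusi. Compatibility with $\ell$-adic local systems enters only in Theorem \ref{thm:uniform}.

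\subsection{Outline}

Sections 2 and 3 contain preliminaries on Hecke correspondences and on buildings. Part (1) is carried out in \S4, and the tools for part (2) are built in \S5. Theorems \ref{thm:main}--\ref{thm:uniform} are proved in \S6, and \S7 contains the examples.

\section{Background: Shimura Varieties}

\subsection{Integral models}

As in \cite{BST25}, the level $\mathsf K$ is neat and a lattice $\V\subset V$ defines local systems on $S$. Put $r=\dim V$. A quantity is \emph{bounded}, or $O(1)$, if it is bounded in terms of $(G,X,V)$; any other dependence will be stated. We take $p$ larger than finitely many such quantities. The following conditions hold for almost all $v$.

\begin{conditions}\label{cond}\hfill
\begin{enumerate}
\item $G$ extends to a reductive subgroup of $\GL(\V_{\Z_p})$, again written $G$, and $\mathsf K=G(\Z_p)\mathsf K^p$. This subgroup is the stabilizer of tensors $s_\alpha$, chosen once over $\Q$, whose orbit map is a closed immersion on $\GL(\V_{\Z_p})/G$. Such tensors exist because $\GL(V)/G$ is affine.
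\item $\cS$ is smooth and has a log smooth compactification. Up to a Tate twist, which we undo, the $p$-adic local system $\V_p$ comes from a log Fontaine--Laffaille module $\cV$. Its Kodaira--Spencer map is immersive. Its Griffiths bundle $\bigotimes_i\det\Fil^i$ descends to an ample bundle on the Baily--Borel compactification $\cS^{\mathrm{BB}}$ \cite[Conditions 4.1]{BST25}.
\item There is a formally \'etale map from the $p$-adic completion of $\cS$ to the stack of $(G,\mu)$-apertures, with \'etale realization the canonical $G(\Z_p)$-local system. A point of $S$ over a complete discretely valued field with perfect residue field is integral if and only if its Galois representation is crystalline \cite[\S1.1]{MY}.
\end{enumerate}
\end{conditions}

The crystals in (2) and (3) agree, as they are attached to the same lattice in the Fontaine--Laffaille range \cite{IKY}.

Let $\kappa\supset k_v$ be algebraically closed, $W=W(\kappa)$, $L=W[1/p]$, and let $\sigma$ be the Frobenius. A point $x\in\cS(\kappa)$ gives an isocrystal $(N_x,F)$, with $F$-invariant tensors $s_\alpha$ and a lattice $\La_x$. \emph{Coordinates} on $N_x$ are a tensor-preserving isomorphism with $V\otimes L$. Put $\La_\circ=\V\otimes W$. A lattice $\La$ has \emph{type $\mu$} if in some coordinates
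\begin{equation}\label{eq:type}
\La=\La_\circ,\qquad F=h\circ\sigma\circ\mu(p),\qquad h\in G(W).
\end{equation}
Here $\mu$ is the minuscule Hodge cocharacter, normalized so that $\La_x$ has type $\mu$. The Hodge filtration on $\La/p\La$ is the one defined by $\mu$. Its $i$-th step is the image of $\La\cap p^iF^{-1}\La$.

We use the following facts about apertures, from \cite{GM} and \cite[\S1.5]{MY}. Over $\kappa$ they are the crystals of type $\mu$. For $\GL_n$ with weights $0,1$ they are $p$-divisible groups. They satisfy Grothendieck--Messing theory. Hence their deformations depend only on the adjoint group, and lifts to $W$ correspond to $G$-filtrations lifting the Hodge filtration. Over $\cO_{L'}$, for $L'/L$ finite, the \'etale realization is fully faithful and crystalline, and $D_{\mathrm{cris}}$ recovers the isocrystal of the special fiber. So a lift of $\La\subset N_x$ to $\cO_{L'}$ gives a filtration on $N_x\otimes L'$.

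\subsection{Hecke correspondences}

For $g\in G(\Q_p)$ let $S_g\to S\times S$ be the Hecke correspondence. Let $\cT_g\subset\cS\times\cS$ be the closure of its image, and $\cZ_g\to\cT_g$ the normalization in $S_g$. Both projections $\cT_g\to\cS$ are proper, by the criterion in Conditions \ref{cond}(3).

The \emph{$p$-Hecke orbits} are the classes of the equivalence relation that the $\cT_g$ generate on geometric points (compare \cite[\S4.2]{BST25}). Two maps from an integral scheme are in the same orbit if their geometric generic points are.

Let $z\in\cZ_g(\kappa)$ lie over $(x,x')$. By flatness, $z$ lifts to some $\cO_{L'}$. The two pullbacks of $\V_p[1/p]$ to $S_g$ are identified, so $D_{\mathrm{cris}}$ gives an isomorphism $\iota_z:N_x\to N_{x'}$ respecting $F$ and the tensors.

\begin{lemma}\label{lem:iota}
The isomorphism $\iota_z$ does not depend on the lift. In particular, it commutes with the automorphisms of $\kappa$ that fix $z$.
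\end{lemma}
\begin{proof}
The relative functor $D_{\mathrm{dR}}$ gives a horizontal isomorphism between the two pullbacks of $\cV$ to the rigid generic fiber of $\cZ_g$. On the tube of $z$, parallel transport trivializes these bundles by $N_x$ and $N_{x'}$. In these trivializations, the value of the isomorphism at a lift of $z$ is the map $\iota_z$ defined by that lift. The tube is connected because $\cZ_g$ is normal \cite[Lemma 7.3.5]{dJ95}, so this value is constant.
\end{proof}

\begin{definition}
Two lattices of type $\mu$ in $N_x$ are \emph{linked} if they have lifts to some $\cO_{L'}$ that give the same filtration on $N_x\otimes L'$.
\end{definition}

\begin{lemma}\label{lem:link}
If $\La'$ is linked to $\La_x$, there are $g$ and a point $z\in\cZ_g(\kappa)$ over some $(x,x')$ with $\iota_z(\La')=\La_{x'}$. We say that $z$ \emph{realizes} $\La'$.
\end{lemma}
\begin{proof}
By formal \'etaleness, the lift of $\La_x$ comes from $\tilde x\in\cS(\cO_{L'})$. As $D_{\mathrm{cris}}$ is fully faithful, the \'etale realization of the lift of $\La'$ is a Galois-stable lattice $g\V_p$ in the representation of $\tilde x$. This defines an $L'$-point of $S_g$. Its second projection is crystalline, hence integral. By full faithfulness, its aperture is the given lift of $\La'$.
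\end{proof}

\subsection{Function fields}\label{ss:ff}

Let $f:C\to\cS$ be as in Theorem \ref{thm:main}, and let $\ol C$ be the compactification of $C$. Put $K=k(C)$ and $\kappa=\ol K$. We regard $f$ as a point of $\cS(\kappa)$ and write $N=N_f$. The group $\Gal_K$ acts semilinearly on $N$.

Choose a separating element $t\in K$. Let $L_0\subset L$ be the fraction field of the Cohen ring of $K^{\sep}$ containing $[t]$, with the derivation $\partial=d/d[t]$. The $F$-isocrystal $f^*\cV[1/p]$ gives an $L_0$-structure $N_0\subset N$ with a connection $\nabla$. A lattice $\La$ is \emph{horizontal} if $\La\cap N_0$ spans $\La$ and is stable under $\nabla_\partial$. This property is preserved by sums, by intersections and by $F$.

Let $f'\in\cS(\ol K)$ be joined to $f$ by a chain of points of the $\cZ_g$. Let $\iota:N\to N_{f'}$ be the composite of the maps $\iota_z$. By properness, $f'$ extends to the normalization of $C$ in any field of definition.

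\begin{lemma}\label{lem:ff}\hfill
\begin{enumerate}
\item $\iota$ comes from an isomorphism of log $F$-isocrystals on a finite cover of $\ol C$.
\item Put $\La'=\iota^{-1}\La_{f'}$. If $F^{-1}\La'$ is horizontal, then $f'\in\cS(K^{\sep})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume $\iota=\iota_z$. A finite extension $K'/K$ is separable over some $k(t^{1/p^m})$. Let $L_{K'}\subset L$ be its Cohen field containing $[t^{1/p^m}]$. The union of the $L_{K'}$ is henselian and dense in $L$, hence algebraically closed in $L$.

Lift $z$ to a finite extension of some $L_{K'}$, and pull back the horizontal isomorphism from the proof of Lemma \ref{lem:iota}. This shows that $\iota$ is algebraic over $L_{K'}$ and commutes with $\nabla$. It is also defined over $L$. So, after enlarging $K'$, it is an isomorphism of $F$-isocrystals over $K'$. It extends to the compact curve, because restriction of log $F$-isocrystals to the generic point is fully faithful (\cite{dJ98}, \cite[\S2.5]{DK}, \cite[Thms 5.3, 7.3]{Ked}).

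(2) Suppose that $f'$ is defined over $(K^{\sep})^{1/p^m}$ with $m\ge1$. The matrix of $\iota$ has entries in some $\sigma^{-j}L_0$. If $j>m$, the identity $\iota F=F\iota$ puts them in $\sigma^{1-j}L_0$. So they lie in $\sigma^{-m}L_0$.

The derivation $d/d[t^{1/p^m}]$ is a unit times $p^m\partial$, so it maps $\La'\cap N_0$ into $p\La'$. The lattices $\La'\cap p^iF^{-1}\La'$ are spanned by elements of $N_0$. Hence the Hodge filtration of $f'$ is spanned by flat sections, and $df'=0$ by Conditions \ref{cond}(2). We may therefore replace $m$ by $m-1$.
\end{proof}

\section{Background: Buildings}

\subsection{Norms}

Let $N=N_x$. The extended building $\cB$ of $\GL(N)$ is the set of additive norms $y(\sum a_ie_i)=\min_i(v_p(a_i)+y_i)$, for bases $(e_i)$ and $(y_i)\in\R^r$. With the Euclidean metric on apartments it is a complete CAT(0) space. A lattice is a norm with integer values. A norm $y$ gives a chain of lattices $\La_s(y)=\{y\ge s\}$.

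Let $\cB_G$ be the closed convex set where $y(s_\alpha)\ge0$ for all $\alpha$, and let $\pi:\cB\to\cB_G$ be the nearest point projection. It does not increase distances. It commutes with every semilinear automorphism fixing the $s_\alpha$.

\begin{lemma}
$\cB_G$ is the extended building of $G$ over $L$, embedded so as to contain $\La_x$.
\end{lemma}
\begin{proof}
It clearly contains that building. In an apartment, $\cB_G$ is defined by integral affine inequalities with bounded linear coefficients. As $p$ is large, its points with coordinates in $\Z_{(p)}$ are dense. Over a tame extension $L'$, such a point becomes a lattice in which the $s_\alpha$ are integral. By Conditions \ref{cond}(1), this lattice is a $G(L')$-translate of $\La_x$. It is Galois-fixed, so it lies in the building over $L$ by tame descent \cite{Pra}.
\end{proof}

\subsection{Split lattices}\label{ss:split}

Fix a maximal torus $T$ in a Borel subgroup of $G_{\Z_p}$. In suitable coordinates $F=b\sigma$, where $b$ is superbasic in the Levi factor $M$ of a standard parabolic $P$. Then $M^{\ad}$ is a product of unramified Weil restrictions of groups $\mathrm{PGL}_j$ \cite[\S3.1]{CKV}. The maximal split central torus $A$ of $M$ is a maximal split torus of the $\sigma$-centralizer $J$ of $b$ in $G$.

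We take $b$ to be a translation $\lambda(p)$ times an element of the Tits group, of length zero in the Iwahori--Weyl group of $M$. Up to the dependence of $\lambda(p)$ on $p$, these choices come from a finite list determined by the root datum and $\mu$. So there is a bounded $n$ such that $T$ splits over $\Q_{p^n}$ and
\[ \phi:=F^n=\tau\sigma^n,\qquad \tau=(n\nu)(p),\qquad n\nu\in X_*(A), \]
where $\nu$ is the Newton cocharacter. In particular $J(\Q_p)\subset G(\Q_{p^n})$.

Write $N=\bigoplus_{j\ge1} N_j$, where $\phi$ has the integer slope $m_j$ on $N_j$ and $m_1<m_2<\cdots$. Put $\phi_j=p^{-m_j}\phi$. A norm is \emph{split} if it is a direct sum of $\phi_j$-invariant norms on the $N_j$. Equivalently, it is fixed by $\tau^{-1}\phi$ and by $(n\nu)(W^\times)$. Hence $\pi$ preserves split norms.

We shall use Zink's lemma \cite[Lemma 9]{Zin}. If a Frobenius-semilinear automorphism $\psi$ of $N$ has nonnegative slopes, then $\sum_{0\le i<r}\psi^i\La$ is $\psi$-stable for every lattice $\La$. The next two lemmas give a form of the finiteness theorem of \cite{RZ} that is uniform in $p$.

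\begin{lemma}\label{lem:split}
Suppose that $\dist(\La,F\La)$ is bounded. Then the largest split lattice $\La'\subset\La$ is at bounded distance from $\La$. For some bounded $q$,
\[ \La'=\sum_j\ \bigcap_{|i|\le q}\phi_j^i\La. \]
\end{lemma}
\begin{proof}
The lattice $\sum_{i<r}\phi_1^i\La$ is $\phi_1$-stable and at bounded distance from $\La$. By the Fitting decomposition, it is the sum of a $\phi_1$-invariant lattice in $N_1$ and a lattice in $\bigoplus_{j>1}N_j$. Induction gives $\La\subset p^{-R}\La'$ with $R$ bounded.

Take $q=R+r$. The inclusion $\subset$ is clear. Let $w=\sum w_l$ lie in the $j$-th intersection. For $l\ne j$, applying $\phi_j^{\pm q}$ gives $w_l\in p^{q|m_l-m_j|-R}\La'$. Hence $\phi_j^iw_l\in\La'$ for $0\le i<r$, and so $\phi_j^iw_j\in\La$ for these $i$. By Zink's lemma, $\La'+\sum_{i<r}W\phi_j^iw_j$ is split. Maximality gives $w_j\in\La'$.
\end{proof}

\begin{lemma}\label{lem:apartment}
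Let $y_1,y_2\in\cB_G$, with $\dist(y_i,Fy_i)$ bounded. There are coordinates with $F=b\sigma$, and an element $a=\eta(p)$ with $\eta\in X_*(A)$, such that $\dist(y_1,\La_\circ)$ and $\dist(y_2,a\La_\circ)$ are bounded.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:split} and projection, each $y_i$ is at bounded distance from a split point of $\cB_G$. On split points, compose $F$ with the translation that cancels $\nu$. This gives an isometry of order dividing $n$. By unramified descent, its fixed locus $\cB_J$ is the extended building of $J$ over $\Q_p$. Taking circumcenters of orbits shows that each $y_i$ is at bounded distance from $\cB_J$.

Any two points of $\cB_J$ can be moved by $J(\Q_p)$ into the apartment of $A$. That apartment lies in the apartment of $T$, within bounded distance of the set of lattices $\eta(p)\La_\circ$, $\eta\in X_*(A)$.
\end{proof}

Let $\Sigma\subset\cS_{k_v}$ be the set of points $x$ with $\La_x$ split. Equivalently, the Hodge and Newton polygons of $F^n$ agree at $x$ \cite[Thm 1.6.1]{Kat}. Thus $\Sigma$ is constructible.

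\begin{lemma}\label{lem:finite}
Let $\cT$ be a composite of finitely many $\cT_g$. For $x\in\cS(\kappa)$, the set $\cT(x)\cap\Sigma$ is finite, of size bounded in terms of $\cT$.
\end{lemma}
\begin{proof}
By constructibility it suffices to prove finiteness. Otherwise the set contains a curve $B$, with generic point $x'$. Every split lattice in $N_x\otimes W(\ol{\kappa(B)})$ is defined over $W(\kappa)$, hence is horizontal. Apply Lemma \ref{lem:ff}(2) to the constant map $x$, with $K=\kappa(B)^p$. It shows that $x'$ is separable over $\kappa(B)^p$, which is absurd.
\end{proof}

\section{Heights of Lattices}

\subsection{The height function}

We keep the notation of \S\ref{ss:ff}. Let $Y$ be the perfection of a finite cover of $\ol C$, which we enlarge freely. Degrees on $Y$ are normalized so that pullback from $\ol C$ preserves them. Evaluate the log crystal $f^*\cV$ on $W(\cO_Y)$, with the Teichm\"uller log structure. This gives a locally free $W(\cO_Y)$-module $\mathcal E$ and an isomorphism $\sigma^*\mathcal E[1/p]\cong\mathcal E[1/p]$. The $s_\alpha$ are global tensors of $\mathcal E[1/p]$, by the full faithfulness used in Lemma \ref{lem:ff}.

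For a lattice $\La\subset N$, let $\tilde\La\subset\mathcal E[1/p]$ be the sheaf of sections lying generically in $\La$. Put $\ol\La=\tilde\La/p\tilde\La$. Suppose that $\tilde\La$ is locally free and $p\La\subset\La'\subset\La$. Then $\tilde\La'$ is the preimage of a subbundle of $\ol\La$, so it is locally free. Starting from $\mathcal E$, we see that every $\tilde\La$ is locally free.

For $\La\subset\La'$, a maximal chain of lattices between them gives a sequence of line bundles on $Y$. Let $\deg(\La'/\La)$ be the sum of their degrees. It does not depend on the chain. Indeed, any two chains are related by moves inside subquotients of length two killed by $p$, where the sum is the degree of a rank two bundle. Frobenius multiplies these degrees by $p$. The number $\deg\ol\La$ is independent of $\La$, so it is zero. Define
\[ \Phi(\La)=\frac1{p-1}\deg(\La/p^jF\La)\qquad(j\gg0). \]
Let $I(\La)<\infty$ be the supremum of the degrees of the subbundles of $\ol\La$, over all $Y$.

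\begin{lemma}\label{lem:Phi}\hfill
\begin{enumerate}
\item $\Phi(p\La)=\Phi(\La)$ and $\Phi(F\La)=p\Phi(\La)$. For $\La\subset\La'$ we have $\Phi(\La')=\Phi(\La)-\deg(\La'/\La)$.
\item $\Phi(\La+\La')+\Phi(\La\cap\La')\le\Phi(\La)+\Phi(\La')$.
\item If $p^j\La\subset\La'\subset p^{-j}\La$, then $\Phi(\La')\ge\Phi(\La)-2jI(\La)$.
\item $\Phi\ge0$.
\item For $f'$ and $\La'$ as in Lemma \ref{lem:ff}, $h(f')=(1-1/p)\Phi(\La')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the additivity of degrees. For (2), add $\La$ to a maximal chain from $\La\cap\La'$ to $\La'$. Each line bundle of the old chain maps nontrivially to the corresponding one of the new chain, so $\deg(\La'/\La\cap\La')\le\deg((\La+\La')/\La)$. For (3), the successive quotients of the chain $\La'\cap p^i\La$ inject into $\ol\La$.

By (3), $p^j\Phi(\La)=\Phi(F^j\La)$ is bounded below by a linear function of $j\ge0$. This proves (4).

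For (5), Lemma \ref{lem:ff}(1) lets us compute with the log crystal of $f'$. Twist it to have nonnegative weights. Strong divisibility says that locally $F^{-1}\tilde\La'=\sum_ip^{-i}\Fil^i$. Hence $\deg(F^{-1}\La'/\La')=\sum_{i\ge1}\deg\Fil^i=h(f')$. Now apply (1).
\end{proof}

Extend $\Phi$ to $\cB$ by $\Phi(y)=\int_0^1\Phi(\La_s(y))\,ds$. In an apartment this function is affine on each alcove. Its convexity across a wall is an instance of Lemma \ref{lem:Phi}(2). So $\Phi$ is convex.

\begin{lemma}\label{lem:proj}
For every $y'\in\cB$ we have $\Phi(\pi y')\le\Phi(y')$.
\end{lemma}
\begin{proof}
Put $y=\pi y'$, and consider the degree zero bundle
\[ \gr(y)=\bigoplus_{s\in\R/\Z}\tilde\La_s(y)/\tilde\La_{s+}(y). \]
Since $Y$ is perfect, each summand has a Harder--Narasimhan filtration with strongly semistable quotients \cite[Thm 2.7]{Lan}. These filtrations are compatible with duals and tensor products \cite{RR}. They refine the lattice chain of $y$. So there is a basis $(e_i)$ of $N$ adapted to $y$, to $y'$, and to these filtrations. Let $\eta_i$ be the Harder--Narasimhan slope attached to $e_i$, so that $\sum\eta_i=0$. In this apartment write $y'=y+\xi$.

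We claim that $y+\epsilon\eta\in\cB_G$ for small $\epsilon>0$. Locally on $Y$ the bundles $\tilde\La_s(y)$ have a common adapted basis, so $\gr$ commutes with tensor operations. The class of $s_\alpha$ in degree zero is therefore a global section of a tensor construction on $\gr(y)$. It lies in the part of slope $\ge0$. Thus each monomial of $s_\alpha$ with $y$-valuation zero has nonnegative $\eta$-weight, which proves the claim. Since $y$ is the nearest point of $\cB_G$ to $y'$, we get $\langle\eta,\xi\rangle\le0$.

Adding a constant to $\xi$ changes neither $\Phi(y')$ nor $\langle\eta,\xi\rangle$, so assume that all $\xi_i\ge0$. Let $U_u\subset\gr(y)$ be the subbundle generically spanned by the $e_i$ with $\xi_i\ge u$. By semistability, $\deg U_u\le\sum_{\xi_i\ge u}\eta_i$. For small $\epsilon>0$, Lemma \ref{lem:Phi}(1) gives
\[ \Phi(y+\epsilon\xi)-\Phi(y)=-\epsilon\int_0^\infty\deg U_u\,du\ \ge\ -\epsilon\langle\eta,\xi\rangle\ \ge\ 0. \]
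Convexity now gives $\Phi(y')\ge\Phi(y)$.
\end{proof}

\subsection{Comparing split lattices}

\begin{lemma}\label{lem:harnack}
If $\La,\La'$ are split and $p^j\La\subset\La'\subset p^{-j}\La$, then $\Phi(\La')\le p^{2nj}\Phi(\La)$.
\end{lemma}
\begin{proof}
Using the chain $\La'\cap p^i\La$, it suffices to show $\Phi(\La')\le p^n\Phi(\La)$ when $\La\subset\La'\subset p^{-1}\La$. In that case $\Phi$ is affine on the segment from $\La$ to $\La'$. Choose an apartment containing both lattices and adapted to the $N_j$. In it, $\phi$ moves both lattices by the same translation $\tau$. So the midpoint of $\La$ and $\La'$ is also the midpoint of $\phi\La$ and $\phi^{-1}\La'$. By convexity,
\[ \Phi(\La)+\Phi(\La')\le p^n\Phi(\La)+p^{-n}\Phi(\La'). \]
This rearranges to the claim.
\end{proof}

The increasing slope filtration $\bigoplus_{i\le j}N_i$ defines a parabolic subgroup of $G_L$. Let $U$ be its unipotent radical.

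\begin{lemma}\label{lem:horizontal}
Let $\La$ be split and horizontal. There are $u_1,u_2\in U(L)$ fixing $\La$, such that every split lattice fixed by $u_1$ and $u_2$ is horizontal.
\end{lemma}
\begin{proof}
The slope filtration is defined over $L_0$ and stable under $\nabla$. Its graded pieces are $T_j\otimes_{\Q_{p^n}}L_0$, where the $\phi_j$-invariants $T_j$ are killed by $\nabla$ \cite{Kat}, \cite[\S\S3--4]{Ked}.

The ring $W$ is topologically free over $\cO_{L_0}$ on the $[t]^i$ with $i\in\Z[1/p]\cap[0,1)$. Let $\mathrm{pr}:L\to L_0$ be the coefficient of $1$. Let $H\in\Lie G_L$ act by $m_j$ on $N_j$. Apply $\mathrm{pr}$ to its matrix in a basis of $\La\cap N_0$, and call the result $H_0$. Then $H_0$ is defined over $L_0$, kills the $s_\alpha$, and preserves $\La$. It also preserves the slope filtration and acts by $m_j$ on the graded pieces. So $H_0=u_1Hu_1^{-1}$ for a unique $u_1\in U(L)$. The differences $m_i-m_j$ are units, so the eigenspaces of $H$ and those of $H_0$ both split $\La$. Hence $u_1\La=\La$.

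Use the eigenspaces of $H_0$ to identify $N_0$ with $\bigoplus T_j\otimes L_0$. Then $\nabla_\partial=\partial+\Theta$, where $\Theta$ strictly lowers the slope filtration. The $s_\alpha$ have $H_0$-weight zero and are $\phi$-invariant, so they are constant in this trivialization. They are also flat. Thus $\Theta\in\Lie U$. Put $u_2=\exp\Theta$.

If $\La'$ is split, then $u_1\La'$ is spanned by lattices in the $T_j$. So a split lattice fixed by $u_1$ is horizontal if and only if $\Theta$ preserves it. As $p>r$, this holds if and only if $u_2$ fixes it.
\end{proof}

\subsection{A point of small height}

\begin{proposition}\label{prop:small}
There is a $\Gal_K$-fixed point $y\in\cB_G$, with $\dist(y,Fy)$ bounded, that has the following property. If $\La$ is a split lattice with $\dist(\La,y)\le R$, then $\Phi(\La)\le p^{O(1+R)}\chi(C)$, and $\tau^m\La$ is horizontal for all integers $m\ge2R$.
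\end{proposition}
\begin{proof}
Write $\chi=\chi(C)$.

\textbf{Step 1.} Start with the log crystal $f^*\cV$ on $\ol C$. If its reduction has a $\nabla$-stable subbundle of positive degree, replace the crystal by the preimage of that subbundle. This lowers $\Phi$ by at least $1$, so the process stops. We obtain a horizontal, Galois-stable lattice $\La_1$.

Consider the Harder--Narasimhan filtration of the final reduction on $\ol C$. A step followed by a gap larger than $\chi$ would be $\nabla$-stable, and it has positive degree. So all gaps are at most $\chi$, and all slopes are at least $-r\chi$. For any bundle $\mathcal F$ of rank at most $r$, the same argument with Cartier descent gives $\mu_{\min}(\sigma^*\mathcal F)\ge p\mu_{\min}(\mathcal F)-r\chi$; compare \cite[\S2]{Lan}. Separable covers preserve semistability. Summing a geometric series, we find that every quotient of $\ol\La_1$ on any $Y$ has slope at least $-2r\chi$.

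\textbf{Step 2.} Let the integer $c$ bound the absolute values of the Hodge weights of $V$, and hence of the slopes of $F$. Put
\[ \La_2=\sum_{|i|<r}p^{c|i|}F^{r+i}\La_1. \]
By Zink's lemma, $\La_2$ is stable under $p^cF$ and $p^cF^{-1}$. The sum of the bundles $(\sigma^{r+i})^*\ol\La_1$ maps generically onto $\ol\La_2$. So the quotients of $\ol\La_2$ have slope at least $-2rp^{2r}\chi$, and $I(\La_2)\le2r^2p^{2r}\chi$. Lemma \ref{lem:Phi}(3), with $\La'=F^{-1}\La_2$, gives
\[ (1-1/p)\Phi(\La_2)\le 2cI(\La_2)\le p^{O(1)}\chi. \]

\textbf{Step 3.} Apply Lemma \ref{lem:split} to $\La_2$, and let $\La_3$ be the image of the resulting split lattice under $\phi^q$. It is built by boundedly many sums and intersections from multiples of the lattices $\phi^i\La_2$, $0\le i\le2q$. So it is horizontal and Galois-stable, and $\Phi(\La_3)\le p^{O(1)}\chi$ by Lemma \ref{lem:Phi}(1), (2) and (4). Also $\dist(\La_3,F\La_3)$ is bounded.

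\textbf{Step 4.} Put $y=\pi(\La_3)$. It is split and Galois-fixed, $\dist(y,Fy)$ is bounded, and $\Phi(y)\le p^{O(1)}\chi$ by Lemma \ref{lem:proj}. One of the split lattices $\La_s(y)$, $0\le s\le1$, satisfies the same bound. Lemma \ref{lem:harnack} now bounds $\Phi(\La)$.

The elements $u_1,u_2$ attached to $\La_3$ by Lemma \ref{lem:horizontal} commute with $\pi$, so they fix $y$. Hence $(u_i-1)\La\subset p^{-m}\La$ for $m\ge2R$. The operators $u_i-1$ strictly lower the slope filtration, and $\tau^m\La=\bigoplus_jp^{mm_j}(\La\cap N_j)$. So $u_1$ and $u_2$ fix $\tau^m\La$, which is therefore horizontal.
\end{proof}

\section{Hecke Operators on Newton Strata}

\subsection{Translations}

The first construction applies to translations of any length and does not enlarge the field of definition.

\begin{lemma}\label{lem:translate}
Let $\kappa_0$ be a perfect field with algebraic closure $\kappa$, and let $x\in\cS(\kappa_0)$. Choose coordinates as in \eqref{eq:type} for $\La_x$, with $\mu$ replaced by a conjugate $\mu'\in X_*(T)$. Let $a=\eta(p)$, where $\eta\in X_*(T)$ is defined over $\Q_p$. Suppose that $a^{-1}ha\in G(W)$, and that $a\La_\circ$ is stable under $\Gal(\kappa/\kappa_0)$. Then $a\La_\circ$ is realized by a $\kappa_0$-point of some $\cZ_g$.
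\end{lemma}
\begin{proof}
We have $a^{-1}Fa=(a^{-1}ha)\circ\sigma\circ\mu'(p)$. So $a\La_\circ$ has type $\mu$, and the filtration $\Fil_{\mu'}$ lifts the Hodge filtrations of both lattices.

Let $\mathcal X$ be the set of all $G$-filtrations on $N_x$ with this property. Put $\mathfrak h=\Lie G_W\cap a(\Lie G_W)a^{-1}$ and $\Gamma_i=\exp(p^i\mathfrak h)$. These are all Galois-stable, and $\Gamma_1$ preserves $\mathcal X$. If $\mathfrak u\subset\Lie G_W$ is the nilradical opposite to $\Fil_{\mu'}$, then
\[ \mathcal X=\exp(p\mathfrak u\cap a\,p\mathfrak u\,a^{-1})\cdot\Fil_{\mu'}. \]
Thus $\mathcal X$ is a single $\Gamma_1$-orbit. The fibers of $\Gamma_{i+1}\backslash\mathcal X\to\Gamma_i\backslash\mathcal X$ are torsors under quotients of the vector space $p^i\mathfrak h/p^{i+1}\mathfrak h$. By the additive Hilbert 90 and completeness, $\mathcal X$ has a Galois-fixed element.

This element determines lifts of both lattices to $W$. The point of $S_g(L)$ that Lemma \ref{lem:link} constructs from them depends only on the two lattices and the filtration. It is therefore Galois-fixed, and so is its reduction.
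\end{proof}

\subsection{The superbasic case}

Use the notation of \S\ref{ss:split}, with $F=b\sigma$. An element of $G(L)$ is \emph{bounded} if it moves $\La_\circ$ a bounded distance. For a conjugate $\mu'\in X_*(T)$ of $\mu$, put
\[ X_{\mu'}=\{m\in M(L):m^{-1}b\sigma(m)\in M(W)\,\sigma(\mu'(p))\,M(W)\}. \]

\begin{lemma}\label{lem:superbasic}
Let $m\in X_{\mu'}$ be bounded. There is a bounded $\lambda\in X_*(T)$ with $\lambda(p)\in X_{\mu'}$, such that $m\La_\circ$ is linked to $\lambda(p)\La_\circ$. The resulting element $g\in G(\Q_p)$ can be taken bounded.
\end{lemma}
\begin{proof}
Retract the building of $M$ onto the apartment of $T$, with center the base alcove. The point $m$ goes to some $\lambda(p)$, with $\lambda$ bounded, and the two points differ by an element of $M^{\mathrm{sc}}(L)$. The retraction commutes with $F$, since $b$ has length zero. It does not increase relative positions in the Bruhat order. As $\mu'$ is minuscule, $\lambda(p)\in X_{\mu'}$.

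It suffices to link the two $M$-apertures. Lifts and filtrations depend only on the adjoint group. We may therefore replace $M$ by $\Res_{\cO/\Z_p}\GL_j$, with $\cO$ unramified, and take the weights to be $0$ and $1$. We then have two $p$-divisible groups with $\cO$-action of the same signature, and an $\cO$-linear isogeny between them of degree $p^{O(1)}$. We must lift this isogeny to characteristic zero, which we do by the classical method of counting equations.

The two deformation rings $R_1,R_2$ are power series rings over $W$ in $\delta=\langle2\rho,\mu'\rangle$ variables, with $\mu'$ taken dominant. By Grothendieck--Messing theory, the locus where the isogeny deforms is cut out by $\delta$ equations. So its ring $R$ has dimension at least $\delta+1$.

On the other hand, $R/p$ is a completed local ring of the projective $R_1/p$-scheme of $\cO$-stable finite flat subgroups, of the given order, whose quotients have the given signature. The geometric fibers of this scheme inject into Rapoport--Zink spaces. By \cite{Ham}, the Newton stratum of a class $b'$ in $\operatorname{Spec}R_1/p$ and the reduced Rapoport--Zink space of $b'$ have dimensions
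\[ \langle\rho,\mu'+\nu_{b'}\rangle-\tfrac12\operatorname{def}(b')\qquad\text{and}\qquad\langle\rho,\mu'-\nu_{b'}\rangle-\tfrac12\operatorname{def}(b'). \]
Their sum is at most $\delta$. Hence $\dim R/p\le\delta$ and $R[1/p]\ne0$, which gives the lift.

The degree of the isogeny bounds the image of $g$ in $M^{\ad}$. The two lifts have the same image in the maximal torus quotient of $M$, since apertures for tori are rigid. So $g$ is bounded.
\end{proof}

\section{Main Argument}

\subsection{Proof of Theorem \ref{thm:main}}

We shall also arrange that the generic point of $f'$ lies in $\Sigma$. Take $y$ from Proposition \ref{prop:small}. By Lemma \ref{lem:apartment}, choose coordinates with $F=b\sigma$ in which $\La_f$ is at bounded distance from $\La_\circ$, and $y$ is at bounded distance from $a\La_\circ$. We make three moves, identifying the successive isocrystals with $N$ through the maps $\iota_z$. By Lemma \ref{lem:iota}, these identifications respect the Galois actions over any field of definition of the points $z$.

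\medskip
\textbf{Moving into the Levi.} By the Iwasawa decomposition, $\La_f=um\La_\circ$ with $m\in M(L)$ and $u$ in the unipotent radical of $P$. Both are bounded. Since $\mu$ is minuscule, the Bruhat decomposition gives
\[ P(L)\cap G(W)\sigma(\mu(p))G(W)=\bigcup_{\mu'}P(W)\sigma(\mu'(p))P(W), \]
with $\mu'$ running over the Weyl conjugates of $\mu$. After changing $um$ by an element of $P(W)$, we have $(um)^{-1}F(um)=h\circ\sigma\circ\mu'(p)$ with $h\in P(W)$. In particular $m\in X_{\mu'}$.

Choose a bounded $a_1=\eta_1(p)$, with $\eta_1\in X_*(A)$ so antidominant that conjugation by $a_1^{-1}$ carries both $P(W)$ and $m^{-1}um$ into $P(W)$. Then $uma_1\La_\circ=ma_1\La_\circ$.

We check that this lattice has a Galois orbit of size $p^{O(1)}$. An element $\gamma\in\Gal_K$ fixing $\F_{p^n}$ acts on $V\otimes L$ as $\varrho(\gamma)\circ(1\otimes\gamma)$, where $\varrho$ is a homomorphism to $J(\Q_p)\subset G(\Q_{p^n})$. The elements $\varrho(\gamma)$ are bounded, because $\La_f$ is Galois-stable. So for bounded $j$, the condition $\varrho(\gamma)\equiv1\pmod{p^j}$ defines a subgroup of index $p^{O(1)}$. If $j$ is large enough, this subgroup acts through $1\otimes\gamma$ on the lattices in question. It fixes $um\La_\circ$, hence its Iwasawa component $m\La_\circ$, and hence $a_1m\La_\circ$.

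Apply Lemma \ref{lem:translate} in the coordinates given by $um$. It realizes $ma_1\La_\circ$ over an extension $\kappa_1/K^{\perf}$ of degree $p^{O(1)}$.

\medskip
\textbf{Moving into $\Sigma$.} Apply Lemma \ref{lem:superbasic} to $ma_1\in X_{\mu'}$. By Lemma \ref{lem:link}, the split lattice $\lambda(p)\La_\circ$ is realized by a point $z\in\cZ_g(\ol K)$, with $g$ in one of finitely many double cosets. The first projection of $z$ is defined over $\kappa_1$, and the second lies in $\Sigma$. By Lemma \ref{lem:finite} and the finiteness of $\cZ_g\to\cT_g$, the point $z$ is defined over an extension $\kappa_2/\kappa_1$ of degree bounded in terms of $S$ and $v$.

\medskip
\textbf{Moving towards $y$.} The split lattice $a\lambda(p)\La_\circ$ is within a bounded integral distance $R$ of $y$. Put
\[ \La'=\tau^{2R+1}a\lambda(p)\La_\circ. \]
By Proposition \ref{prop:small}, $\Phi(\La')\le p^{O(1)}\chi(C)$ and $\phi^{-1}\La'$ is horizontal. Hence $F^{-1}\La'$ is horizontal.

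Split lattices come from $\Q_{p^n}$, so there are only $p^{O(1)}$ of them within a bounded distance of $y$. As $y$ is Galois-fixed, $\La'$ is Galois-stable over an extension $\kappa_3/\kappa_2$ of degree $p^{O(1)}$. The lattice $\lambda(p)\La_\circ$ has coordinates as in \eqref{eq:type} with $h\in M(W)$, and $\tau^{2R+1}a$ is central in $M$. So Lemma \ref{lem:translate} gives $f'\in\cS(\kappa_3)$ with lattice $\La'$.

By Lemma \ref{lem:ff}(2), $f'$ is defined over $\kappa_3\cap K^{\sep}$. The degree of this field over $K$ is bounded in terms of $S$ and $v$. By Lemma \ref{lem:Phi}(5), $h(f')\le p^{O(1)}\chi(C)$.

\medskip
\textbf{The $\mu$-ordinary case.} Here there are coordinates with $\La_f=\La_\circ$ and $F=\sigma\circ\mu(p)$, with $\mu$ dominant \cite[\S7]{Wor}. We have $M=T$, and $J$ is the centralizer of $\nu$. The first two moves are not needed, and we may take $\lambda=0$. It remains to choose $a$ so that $a\La_\circ$ is stable under all of $\Gal_K$.

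The cocharacter $\mu$ is defined over $W(k_v)$. So every $\gamma\in\Gal_K$ acts as $\varrho(\gamma)\circ(1\otimes\gamma)$ with $\varrho(\gamma)\in J(\Z_p)$. Up to a bounded central translation, $\cB_J$ is the standard building of $J$ through $\La_\circ$. The point of $\cB_J$ nearest to $y$ thus gives a point of the standard building fixed by every $\varrho(\gamma)$. After a change of coordinates by $J(\Z_p)$, this point is $\La_\circ+\xi$ with $\xi\in X_*(A)_\R$.

Round $\xi$ down in the basis of fundamental coweights of a chamber containing it. We get $\eta\in X_*(A)$ at bounded distance from $\xi$, with $\alpha(\eta)$ between $0$ and $\alpha(\xi)$ for every root $\alpha$ of $J$. An element of $J(\Z_p)$ fixing $\La_\circ+\xi$ fixes the enclosure of that point and $\La_\circ$. So it fixes $\La_\circ+\eta=\eta(p)^{-1}\La_\circ$. With $a=\eta(p)^{-1}$, the third move is defined over $K^{\perf}$, and $f'\in\cS(K)$. \qed

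\subsection{Proof of Theorem \ref{thm:higher}}

We may assume that $\dim B>0$. After shrinking, $B$ is smooth, geometrically connected over a finite field $k$, and open in a normal projective variety $\ol B$. Fix a projective embedding of $\ol B$, and put $K=k(B)$. Cut $B$ by $\dim B-1$ generic hyperplanes. This gives a smooth geometrically connected curve $C$ over the perfect closure $k_1$ of the field of their coefficients. Put $K_1=k_1(C)\supset K$.

Given $f:B\to\cS$, apply Theorem \ref{thm:main} to $f|_C$. The resulting point $f'$ lies in $\Sigma$, so $f'\in\cS(\ol K)$ by Lemma \ref{lem:finite}. The chain joining it to $f$ can then be chosen over $\ol K$. The field $K_1$ is purely inseparable over a purely transcendental extension of $K$. Hence $f'$ has at most $d$ conjugates over $K$.

It is also separable over $K$. Otherwise some $w\in K^{\sep}$ with $dw\ne0$ would become a $p$-th power in $K_1^{\sep}$. Then $dw$ would vanish on the tangent line of $C$. This is impossible, since that line is a generic point of the projectivized tangent space of $B$ over $K$.

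So $[K(f'):K]\le d$. The number $h(f')\le p^e\chi(C)$ is the Weil height of $f'\in\cS^{\mathrm{BB}}(\ol K)$, for the Griffiths bundle and the chosen polarization of $\ol B$. Since $k$ is finite, Northcott's theorem leaves finitely many possibilities for $f'$. \qed

\subsection{Proof of Theorem \ref{thm:uniform}}

For almost all $v$, the adjoint $\ell$-adic local system extends to $\cS$. By Abhyankar's lemma it is tame. It has infinite local monodromy wherever a curve meets the boundary, as in characteristic zero \cite[\S2]{BST24}. At closed points it has the same characteristic polynomials of Frobenius as the adjoint $F$-isocrystal (\cite{HKKP}, and \cite{Kis} for factors of abelian type). Its two pullbacks to $\cZ_g$ agree, by normality.

\begin{lemma}\label{lem:rigid}
A map from a smooth connected curve to $\cS$, with generic point in $\Sigma$ and trivial geometric adjoint monodromy, is constant.
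\end{lemma}
\begin{proof}
The map extends to the compact curve. By specialization we may assume that it is defined over a finite field. By compatibility, the adjoint Newton polygon is constant. Hence the Newton point is constant.

The Hodge polygon of $\phi$ rises under specialization and lies below the Newton polygon. So the two polygons agree everywhere. By \cite[Thm 2.4.2]{Kat}, the crystal is filtered by twists of unit-root $F^n$-crystals. Their reductions have degree zero. It follows that $\Phi(\phi\La)=\Phi(\La)$ for the generic lattice $\La$, and so $\Phi(\La)=0$. The Griffiths bundle is ample, so the map is constant.
\end{proof}

We shall use the following remark. Two homomorphisms to $G^{\ad}(\Q_\ell)$ are equal if they agree on a normal subgroup with Zariski dense image, because the centralizer of that image is trivial.

The curves with a given bound on $\chi(C)$ are parametrized by a $k_v$-scheme $\mathcal H$ of finite type. The maps $f'$ of Theorem \ref{thm:main} give curves of uniformly bounded bidegree in $\ol C\times\cS^{\mathrm{BB}}$. These are points of a relative Chow scheme $\mathcal Q\to\mathcal H$ of finite type. Call a geometric point of $\mathcal Q$ \emph{good} if it is an integral curve whose normalization $C'$ over $C$ satisfies the following:
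\begin{itemize}
\item $C'$ maps to $\cS$, with generic point in $\Sigma$;
\item its adjoint monodromy is Zariski dense, and is the restriction of a tame representation of $\pi_1(C)$.
\end{itemize}
If $f$ has maximal monodromy, then $f'$ gives a good point, by the remark. It suffices to show that the good points lie in a constructible set that is quasi-finite over $\mathcal H$.

Take an irreducible locally closed $\mathcal Q_1\subset\mathcal Q$ in which good points are dense. After shrinking and a finite base change, the curves $C'$ form a smooth family with \'etale boundary. By specialization of tame fundamental groups, the generic point of $\mathcal Q_1$ is good.

Let $D$ be a component of the geometric generic fiber of $\mathcal Q_1$ over its image in $\mathcal H$. Let $\mathcal C'\to C\times D$ be the family over it. On $\mathcal C'$ we have the adjoint local system from $\cS$, and the tame local system from $C$. They agree on the geometric generic fiber of $\mathcal C'\to D$, so they agree by the remark. The adjoint monodromy is therefore trivial on the fibers of $\mathcal C'\to C$. By Lemma \ref{lem:rigid}, the image of $\mathcal C'$ in $C\times\cS$ is a curve. So $D$ is a point. Noetherian induction on $\mathcal Q$ finishes the proof. \qed

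\section{Examples}

\subsection{The power of $p$}\label{ss:curves}

Take a cyclic totally real field of degree $m>1$, and a quaternion algebra over it that is split at exactly one real place. Let $S$ be a Shimura curve for its adjoint group $G$, let $V=\Lie G$, and let $p$ be inert. The Griffiths bundle has twice the degree of the canonical bundle.

Let $f:C\to\cS_{\ol\F_p}$ be the composite of a purely inseparable map of degree $p^{m-1}$ with any connected finite \'etale cover of a component. Then $h(f)=2p^{m-1}\chi(C)$. By the congruence relation \cite{Car}, the $p$-Hecke translates of $f$ are, up to automorphisms, its twists by integral powers of the $p^m$-Frobenius. Only the nonnegative powers are separable over $C$. So $h(f')\ge2p^{m-1}\chi(C)$ on every separable cover.

\subsection{Proof of Theorem \ref{thm:counter}}

We work over $k=\ol\F_p$. Give $\Pi=\Z_{p^2}^5$, with basis $e_i$ for $i\in\Z/5$, the form $\{x,y\}=\sum x_i\sigma(y_i)$. Let $\zeta$ be a primitive fifth root of unity. Since $5\mid p+1$, the operator $\gamma e_i=\zeta^ie_i$ is unitary. Let $\mathcal Y$ be the projective scheme of nonzero totally isotropic subspaces of $\Pi\otimes k$. It contains the Fermat threefold $\mathcal Y_1$ of isotropic lines. Every $\gamma$-stable subspace is spanned by basis vectors, so $\gamma$ has no fixed point on $\mathcal Y$.

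\begin{lemma}\label{lem:elliptic}
There is an ordinary elliptic curve $E_0$, on which $\gamma$ acts by a translation of order $5$, with an equivariant map $E_0\to\mathcal Y_1$.
\end{lemma}
\begin{proof}
Let $c^{p+1}=-1$. The $\gamma$-eigenvectors $w_i=e_{i+1}\wedge e_{i-1}+c\,e_{i+2}\wedge e_{i-2}$ span a totally isotropic subspace of $\wedge^2(\Pi\otimes k)$. By the Pl\"ucker relations, $\sum x_iw_i$ is decomposable exactly when
\[ x_i^2+c\,x_{i+1}x_{i-1}-c^{-1}x_{i+2}x_{i-2}=0\qquad(i\in\Z/5). \]
These are Bianchi's equations. They define a smooth curve $E_0$ of genus one for all but ten nonzero values of $c$ \cite[Ch.\ IV]{Hul}, and we avoid those values. The element $\gamma$ has no fixed point on $E_0$, so it acts by a translation.

The form is degenerate on the plane attached to the generic point of $E_0$. Its left radical descends to $k(E_0)^\gamma$, so it contains an equivariant line. This line is isotropic and gives the map.

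We have $c^p=-1/c$, and doubling the indices interchanges the parameters $c$ and $-1/c$. Composing this permutation with Frobenius gives a self-map $\varphi$ of $E_0$ of degree $p$, with $\varphi\gamma=\gamma^{\pm2}\varphi$. If $E_0$ were supersingular, we would have $\varphi^2=-p$ on its Jacobian. Then $4\equiv-p\equiv1\pmod5$, a contradiction.
\end{proof}

\textbf{Lattices.} Let $\mathbb Y$ be the principally polarized supersingular $p$-divisible group of signature $(1,0)$. Consider principally polarized groups of signature $(3,2)$ over $\kappa$, with a polarized $\Z[i]$-linear quasi-isogeny to $\mathbb Y^5$. By Dieudonn\'e theory \cite[\S1]{Vol}, they correspond to the lattices $\La\subset\Pi\otimes L$ with
\[ p\La^\vee\subset\La\subset\La^\vee,\qquad\dim\La^\vee/\La=2. \]
An isotropic line gives such a lattice: take $p\La^\vee$ to be its preimage in $\Pi\otimes W$.

Conversely, every such lattice canonically gives a point of $\mathcal Y$. Let $j$ be least with $p^j\La^\vee\subset\Pi\otimes W$. Then $j\ge1$, since $\La\ne\La^\vee$. As $\{\La^\vee,\La^\vee\}\subset p^{-1}W$, the image of $p^j\La^\vee$ in $\Pi\otimes\kappa$ is nonzero and totally isotropic.

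\medskip
\textbf{The curves.} On the $\mu$-ordinary locus of a Picard modular surface of signature $(2,1)$, the slope $1/2$ part is a form of $\mathbb Y$. The monodromy on the three slope pieces has the shape $(z,u,\bar z^{-1})$. Its determinant is unramified, so $u\equiv z^{p-1}\pmod p$ on inertia. The Igusa cover defined by $z\bmod p$ has degree $p^2-1$ and is totally ramified along the supersingular locus \cite[\S2.4]{dSG}. Thus, on a curve transverse to that locus, $u\bmod p$ defines a $\mu_{p+1}$-cover $B'$ with a totally ramified point.

Let $\gamma\in\mu_{p+1}^5$ act on $Q=(B')^5$. It has a smooth fixed point. On $Q/\gamma$ we have the product $\mathcal A$ of five abelian threefolds, of signature $(10,5)$. Its slope $1/2$ part is a form of $\mathbb Y^5$. Its monodromy on $\Pi$ is diagonal, and is given modulo $p$ by the cover $Q\to Q/\gamma$.

Let $\mathcal W\to\Delta$ be the elliptic surface over $X_1(5)$, with $\gamma$ acting by the universal translation. The node of a fiber of type $I_1$ is a smooth point of $\mathcal W$ fixed by $\gamma$. At the fixed point of $Q$, choose eigen-coordinates $z_i$, one from each factor. Choose nonzero eigenfunctions $u_i$ on $\mathcal W$, vanishing at the node, with the same eigenvalues. The equations $z_i=u_i$ define a $\gamma$-stable surface in $Q\times\mathcal W$ through the fixed point, \'etale over $\mathcal W$ there.

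Replace $\Delta$ by its normalization in the function field of this surface. The element $\gamma$ still acts trivially on $\Delta$, because it fixes a point unramified over $X_1(5)$. Let $C'_t$ be the normalized general fibers of the surface, and put $C_t=C'_t/\gamma$. Then $\chi(C_t)$ is bounded as $t$ varies.

\emph{The geometric generic fiber $C'_{\bar\eta}$ has no equivariant map to $\mathcal Y$.} Indeed, the node gives an annulus that $\gamma$ rotates. A Gauss valuation of irrational radius on this annulus is $\gamma$-invariant and has residue field $k$. Its center on $\mathcal Y$ would be a fixed point.

\emph{Infinitely many closed fibers $C'_t$ have an equivariant map to $\mathcal Y_1$.} Indeed, $E_0$ is ordinary, so infinitely many elliptic curves are isogenous to it by isogenies of degree prime to $5$. Pulling back the $5$-torsion point gives infinitely many $t$ with equivariant maps $C'_t\to\mathcal W_t\to E_0\to\mathcal Y_1$.

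For each such $t$, use the resulting lattice to modify the slope $1/2$ part of $\mathcal A$ over $k(C_t)^{\perf}$. The new abelian variety is principally polarized, of signature $(5,5)+(3,2)=(8,7)$. A twist by an even power of Frobenius is defined over $k(C_t)$, and it has good reduction on $C_t$. This defines $f_t:C_t\to\cS$.

\medskip
\textbf{Unboundedness.} Suppose that each $f_t$ has a translate $f'_t:C_t\to\cS$, with degree bounded independently of $t$. Its abelian variety is $\Z[i]$-linearly quasi-isogenous to $\mathcal A$. The quasi-isogeny is defined over $k(C_t)^{\perf}$, because the $3$-torsion is rational \cite{Sil}. Its multiplier has even valuation, because $15$ is odd. After scaling, the multiplier is a $p$-adic unit.

By the degree bound, there are an irreducible variety $D$ dominating $\Delta$ and a family of maps to $\cS$ over $D$, in which the $f'_t$ are Zariski dense. On a dense open subset of the total space, the Newton polygon is constant. There the slope $1/2$ part gives a Hermitian $\Q_{p^2}$-local system. Fix a monodromy-stable lattice $\Pi_1$ in it.

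On a fiber $f'_t$, this local system also contains the stable self-dual lattice $\Pi$. Some diagonal monodromy element reduces to $\gamma$, so it has distinct eigenvalues modulo $p$. Therefore $\Pi_1=\bigoplus p^{n_i}\Z_{p^2}e_i$. Comparing $\Pi_1$ with its dual gives $|n_i|\le R$, with $R$ independent of $t$.

Consider the finite cover that trivializes both $p^{-R}\Pi_1/p^{R+1}\Pi_1$ and the $\gamma$-cover. Its geometric monodromy group is the same on the generic fiber as on all fibers over a dense open subset of $D$. That subset contains some $f'_t$. So the geometric monodromy of the generic fiber also preserves $\Pi$, and acts on $\Pi/p$ through the $\gamma$-cover.

The generic Dieudonn\'e lattice now gives a Galois-invariant point of the twist of $\mathcal Y$. After composing with an even power of Frobenius, and specializing the field of constants to that of $\bar\eta$, we obtain an equivariant map $C'_{\bar\eta}\to\mathcal Y$. This is a contradiction. \qed

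\end{document}
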